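\documentclass{amsart}
\usepackage{amssymb}
\title{Pseudoholomorphic Curves with Torsion in Nearly K\"ahler $\mathbf{CP}^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\CP}{\mathbf{CP}^3}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\so}{\mathfrak{so}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\subjclass[2020]{Primary 53C42; Secondary 53C38, 32Q65}
\keywords{Nearly K\"ahler manifolds, pseudoholomorphic curves, minimal surfaces in $S^4$}
\begin{abstract}
We study the closed pseudoholomorphic curves in the nearly K\"ahler $\CP$ that have torsion, that is, are neither vertical nor horizontal nor null-torsion. We show that such a curve of genus $g$ and degree $d$ exists if and only if $-3(g-1)\le d\le g-1$. For $g\ge 2$ each of these degrees is attained by infinitely many simple immersed curves. The construction also shows that an immersion of a closed oriented surface of genus $g$ in $S^4$ is regularly homotopic to a minimal immersion that is not superminimal exactly when its normal Euler number satisfies $|e|\le 4(g-1)$.
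\end{abstract}
\maketitle

\section{Introduction}
Pseudoholomorphic curves in a nearly K\"ahler $6$-manifold are minimal surfaces, and the cones over them are associative. There is no general existence theory for them, and the large families we know come from algebraic geometry. Bryant found the null-torsion curves in $S^6$ \cite{Bryant2} and the horizontal curves in $\CP$ \cite{Bryant1}. Xu \cite{Xu} attached to a curve in $\CP$ three holomorphic sections $\mathbf I_1$, $\mathbf I_2$ and $\mathbf{II}$, which vanish identically on the vertical, the horizontal and the null-torsion curves respectively. He reduced the null-torsion curves to Bryant's horizontal ones and proved that every rational curve lies in one of the three classes.

We say that the remaining curves \emph{have torsion}. By Eells and Salamon \cite{ES} they are the twistor lifts of the branched minimal surfaces in $S^4$ that are not superminimal. Xu observed that counting the zeros of his sections restricts them: the genus and the degree must satisfy
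\begin{equation}\label{range}
-3(g-1)\le d\le g-1 .
\end{equation}
For an unbranched minimal surface this says that the normal Euler number $e=2d+2g-2$ satisfies $|e|\le4(g-1)$. Few values are known to occur. One has $e=0$ for Lawson's surfaces \cite{Lawson} and all other surfaces in $S^3$, for the non-superminimal tori of \cite{FPPS,Aslan}, and for every embedded orientable surface. Nonzero values arise from double covers of the nonorientable surfaces of Karpukhin, Kusner, McGrath and Stern \cite{KKMS}. We know of no earlier construction that prescribes $e$.

In this paper we prove that \eqref{range} is the only restriction on the genus and the degree (Theorem \ref{main} and Corollary \ref{cor}). For every $g\ge2$, each of the $4g-3$ degrees in \eqref{range} is attained by infinitely many noncongruent simple curves with torsion, and their projections are linearly full minimal immersions in $S^4$ without branch points. This determines the regular homotopy classes of closed oriented surfaces in $S^4$ that contain a non-superminimal minimal immersion.

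The curves are glued from lines, alternately horizontal and vertical, arranged in long chains along a trivalent graph. Each vertex of the graph is a horizontal or a vertical line, and the choice is free. A vertical vertex projects to a small minimal surface with three ends which adds $2$ to $e$, while a horizontal one adds nothing. The idea of joining many spheres along a balanced graph is due to Kapouleas \cite{Kap}. The closest earlier work is that of Haskins and Kapouleas \cite{HK}, who built special Legendrian surfaces from chains of great spheres that slide and twist. We use fluxes as in \cite{KKS}, and the gluing scheme follows \cite[\S7.2]{DK}.

\section{Twistor Lifts, Fluxes and Necks}
A point of $\CP$ is a point of $S^4$ together with a positive orthogonal complex structure on its tangent space. Let $\pi:\CP\to S^4$ be the projection and $T\CP=\mathcal H\oplus\mathcal V$ the splitting into horizontal and vertical parts. The nearly K\"ahler structure $J$ is tautological on $\mathcal H$ and opposite to the integrable structure on $\mathcal V$. It is preserved by $SO(5)$ and reversed by the antipodal map of the fibers, which is an isometry. Let $\omega$ be its fundamental $2$-form. We use two standard facts \cite{Gray}. The form $\psi=\frac13d\omega$ is the real part of a nowhere vanishing $(3,0)$-form, so $c_1=0$. The Nijenhuis tensor takes two complex independent vectors to a nonzero vector orthogonal to their complex span.

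For a map $X$ from a Riemann surface $(M,J_M)$ to $\CP$ put
\[E(X)=dX+J\circ dX\circ J_M,\qquad f=\pi\circ X .\]
A \emph{curve} is a nonconstant map with $M$ connected and $E(X)=0$. It is \emph{simple} if it is not a multiple cover. By \cite{ES}, $X\mapsto f$ is a bijection from the nonvertical curves to the branched minimal immersions, and $X$ is called the lift of $f$.

The holomorphic sections $\mathbf I_1$ and $\mathbf I_2$ of \cite{Xu} are the horizontal and vertical parts of $dX$. The zeros of $\mathbf I_1$ are the branch points of $f$, and $\mathbf I_1$ spans a line bundle $L\subset X^*\mathcal H$. With $N_X=X^*\mathcal H/L$, the torsion $\mathbf{II}$ is a holomorphic section of $N_X\otimes L^*\otimes T^*M$. Composing $f$ with a reflection of $S^4$ exchanges horizontal and null-torsion lifts \cite[\S3.2]{Aslan}. We call $f$ \emph{superminimal} if its lift is of either kind.

For closed $M$ the \emph{degree} $d$ is that of $X^*\mathcal O(1)$. Then $\deg X^*\mathcal H=-\deg X^*\mathcal V=2d$. A fiber has degree $-1$. A horizontal curve is holomorphic in the usual sense and has positive degree, equal to $1$ for the lift of a great $2$-sphere. If $f$ is an immersion, then $L=TM$ and $N_X$ is its normal bundle, so
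\begin{equation}\label{de}
2d=2-2g+e .
\end{equation}

\begin{lemma}\label{necessary}
A closed curve with torsion satisfies \eqref{range}.
\end{lemma}
\begin{proof}
This is Xu's argument. Let $r_1,r_2,p\ge0$ count the zeros of $\mathbf I_1,\mathbf I_2,\mathbf{II}$. Then $\deg L=2-2g+r_1$ and $\deg N_X=2d-\deg L$. Hence $r_2=2(g-1)-2d$ and $p+2r_1=6(g-1)+2d$.
\end{proof}

\begin{remark}
Thus $2r_1+r_2+p=8(g-1)$. The 2006 version of \cite{Xu} has $6(g-1)$ here, one factor $TM$ having been dropped.
\end{remark}

Regard $W\in\so(5)$ as a vector field on $\CP$ and on $S^4$. The \emph{flux} of $X$ through an oriented loop is the linear function $F(W)=\oint X^*(\iota_W\omega)$. In a holomorphic coordinate $x+iy$ on $M$,
\begin{equation}\label{closed}
d\,X^*(\iota_W\omega)=-3X^*(\iota_W\psi)=-3\,\psi\big(W,E(X)\partial_x,X_y\big)\,dx\wedge dy .
\end{equation}
So the flux of a curve depends only on the homology class of the loop. The sum of $\omega$ and a suitable positive multiple of the Fubini--Study form is a positive multiple of $\langle J\,d\pi,d\pi\rangle$. Since $W$ is Hamiltonian for the Fubini--Study form,
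\begin{equation}\label{down}
\iota_W\omega=\mathrm{const}\cdot\langle JW,d\pi\rangle+\text{exact}.
\end{equation}
On a curve, therefore, $F(W)$ is a fixed nonzero multiple of $\oint\langle W(f),*df\rangle$.

Let $P$ be a fiber or the lift of an oriented great $2$-sphere, and let $D:W^{1,4}\to L^4$ be the linearization of $E$ at the inclusion of $P$. For a $T\CP$-valued $(0,1)$-form $\eta$ on $P$ set
\[\lambda_W(\eta)=-3\int_P\psi(W,\eta(\partial_x),\partial_y)\,dx\,dy .\]
As $\psi$ is nondegenerate, $\lambda_W=0$ exactly when $W$ is tangent to $P$.

\begin{lemma}\label{rigid}
The image of $D$ is the common kernel of the $\lambda_W$, $W\in\so(5)$.
\end{lemma}
\begin{proof}
Integrating \eqref{closed} over $P$ and linearizing gives $\lambda_W\circ D=0$. The real index of $D$ is $6$, the dimension of the space of holomorphic vector fields on $P$. It therefore suffices to show that every $\xi\in\ker D$ is the sum of an element of $\so(5)$ and a field tangent to $P$, which is then holomorphic.

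By \eqref{closed} and \eqref{down} the forms $\langle W(f),*df\rangle$ stay closed to first order along $\xi$. This means that $f$ stays harmonic to first order. If $P$ is a fiber, $d\pi(\xi)$ is then a harmonic map from $P$ to a vector space. It is constant, and after subtracting some $W$ the field $\xi$ is vertical, as required.

If $P$ is the lift of a great sphere, the normal part $\nu$ of $d\pi(\xi)$ satisfies $\Delta\nu+2\nu=0$. It is linear, and after subtracting some $W$ we have $\nu=0$. The vertical part of $\xi$ is a skew endomorphism $\dot J$ anticommuting with $J$, so it exchanges the tangent and normal planes. The normal component of the linearization of $df\circ J_M=J\circ df$ reads $\dot J\circ df=0$. Hence $\dot J=0$, and $\xi$ is tangent to $P$.
\end{proof}

We now impose one symmetry. Split $\R^5=\R^3\oplus\R^2$, with bases $e_0,e_1,e_2$ and $e_3,e_4$. Let $\kappa$ be the rotation of $\R^2$ through $\pi$ followed by the antipodal map of the fibers. This antiholomorphic involution commutes with
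\[G=SO(3)\times SO(2),\]
whose Lie algebra $\mathfrak g=\so(3)\oplus\R B$ is the $\kappa$-invariant part of $\so(5)$. The fixed points of $\kappa$ are the complex structures over $S^2\subset\R^3$ that exchange $TS^2$ and $\R^2$, and $G$ acts transitively on them.

Let $V$ be the fiber over $e_0$. On $T_{e_0}S^4$ use the positive complex coordinates $Y_1=y_1+iy_2$ and $Y_2=y_3+iy_4$. Then $V$ has a $J$-holomorphic coordinate $z$, in which the $(1,0)$-vectors of the structure $z$ are those with components
\begin{equation}\label{plane}
(Y_1,\bar Y_1,Y_2,\bar Y_2)=(m,-zn,n,zm),\qquad m,n\in\C .
\end{equation}
Here $\kappa(z)=1/\bar z$. Let $o$ be the point $z=1$. It lies on the lift $H$ of the suitably oriented great sphere in $\mathrm{span}(e_0,e_2,e_3)$, and $H$ is $\kappa$-invariant.

The connected stabilizer $K_H\subset G$ of $H$ consists of the rotations of $\R^3$ through angles $\alpha$ about $e_1$. The stabilizer $K_V$ of $V$ consists of the rotations $(Y_1,Y_2)\mapsto(e^{i\alpha}Y_1,e^{i\beta}Y_2)$, which act by $z\mapsto e^{-i(\alpha+\beta)}z$. We call $e_1$ the \emph{axis} of $H$ and $e_0$ the axis of $V$. Let $A\in\so(3)\cong\R^3$ generate the rotations of the $(e_0,e_1)$-plane. It is perpendicular to both axes, and the vector $A(o)$ is orthogonal to $H$ and $V$.

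In a chart centered at $o$ whose differential there is complex linear, $E(X)$ corresponds, by an invertible matrix depending smoothly on the point, to
\[E_0(x)=\bar\partial x+Q(x)\overline{\partial x},\qquad Q(0)=0 .\]
For small $t>0$ the \emph{neck} of size $t$ is the annulus $uv=t$, $|u|,|v|\le1$. On it we write $u=\sqrt t\,e^{-\zeta}$ and $v=\sqrt t\,e^{\zeta}$, where $\zeta=\tau+i\theta$, $|\tau|\le l/2$ and $l=\log(1/t)$.

\begin{lemma}\label{chart}
After rescaling $A$, there is such a chart $\Phi(u,v,w)$ with the following properties. The maps $\Phi(u,0,0)$ and $\Phi(0,v,0)$, for $|u|,|v|\le1$, are holomorphic parametrizations of small discs in $H$ and $V$. The involution $\kappa$ is complex conjugation, and $\exp(sA)$ is $w\mapsto w+s$. On the neck of size $t$,
\[E_0(u,v,t\tau)=O\big(t(|u|+|v|)\big)\,d\bar\zeta .\]
\end{lemma}
\begin{proof}
Choose a $\kappa$-equivariant chart in which the two discs are coordinate axes and $\partial/\partial\re w=A$ at $o$. Restrict it to $\re w=0$ and extend by the flow of $A$. Then $Q$ does not depend on $\re w$. We have $E_0(u,v,0)=Q(u,v,0)(-\bar u,\bar v,0)^{\top}d\bar\zeta$. The coefficient vanishes on both axes, so it equals
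\[q_0\bar u\bar v+q_1\bar uv+q_2u\bar v+O\big(|uv|(|u|+|v|)\big),\]
and the vectors $q_k$ are real by symmetry. Precomposing the chart with $x\mapsto x+q_1\bar uv-q_2u\bar v$ removes $q_1$ and $q_2$ and keeps the other properties. The vector $q_0=Q_{\bar u}\partial_v-Q_{\bar v}\partial_u$ is a nonzero multiple of the Nijenhuis tensor on the two axes. It therefore points along $A(o)$, and we rescale $A$ so that $q_0=(0,0,-\frac12)$. The term $q_0t$ now cancels $\bar\partial(0,0,t\tau)$.
\end{proof}

A \emph{configuration} is a finite connected bipartite graph with the following data. Its vertices, called \emph{components}, are copies of $H$ and $V$, each of valence $2$ or $3$. Each edge, called a \emph{node}, joins a copy of $H$ to a copy of $V$. It carries \emph{frames} $\gamma\in K_H$ and $\gamma'\in K_V$ and a size $t\in[\eps/2,2\eps]$. The frames move the two discs of Lemma \ref{chart}. They range over a fixed compact set on which the discs on each component are disjoint. Replacing each pair of discs by a neck gives a closed Riemann surface $M$. All constants below are independent of $\eps$ and of the configuration, in particular of the number of components.

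For $P=H,V$ the functionals $\lambda_W$, $W\in\mathfrak g/\mathfrak k_P$, are linearly independent. By analyticity they remain so on forms supported in any given open set. Choose a space $O_P$ of smooth $\kappa$-invariant $(0,1)$-forms that is dual to them and is supported away from all $K_P$-translates of the disc. By Lemma \ref{rigid} it is a complement to the image of $D$ among the invariant forms.

Suppose that each component $P$ carries a $\kappa$-invariant field $\xi_P$, small in $W^{1,4}$, and put $X_P=\exp\xi_P$. Forms along $X_P$ are identified with forms along $P$ by complex linear parallel transport. At a node the point $X_H(\gamma o)$ is fixed by $\kappa$. Using a fixed local section of $G\to G\cdot o$, write it as $\gamma h\,o$ with $h\in G$ near the identity. Define $x_H$ on the unit disc by
\[\Phi(x_H(u))=(\gamma h)^{-1}X_H\big(\gamma\,\Phi(u,0,0)\big),\]
so that $x_H(0)=0$. Define $h'$ and $x_V(v)$ in the same way. On the neck put
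\begin{equation}\label{ansatz}
x=\chi(v)\,x_H(u)+\chi(u)\,x_V(v)+\big(0,0,t\,b(\tau)\big).
\end{equation}
Here $\chi$ is radial, equals $1$ on the disc of radius $e^{-1}$ and vanishes near the unit circle. The function $b$ equals $\tau$ for $|\tau|\le l/2-1$, equals $\pm l/2$ near the ends, has bounded derivative and depends continuously on $t$. Near the two ends,
\begin{equation}\label{ends}
\Phi(x)=\exp(-\tfrac12tlA)(\gamma h)^{-1}X_H,\qquad
\Phi(x)=\exp(\tfrac12tlA)(\gamma'h')^{-1}X_V .
\end{equation}
So the maps on the pieces of $M$ agree up to elements of $G$. They can be moved by $G$ to form a single map $M\to\CP$ exactly when the product of these elements around every cycle, which we call the \emph{holonomy}, is trivial.

\begin{lemma}\label{glue}
For small $\eps$ there are fields $\xi_P$ and forms $o_P\in O_P$ with $\|\xi_P\|_{W^{1,4}}+|o_P|\le C\eps$ such that $E(X_P)=o_P$ outside the discs and $E_0(x)=0$ on every neck. They depend continuously on the frames and sizes.
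\end{lemma}
\begin{proof}
On a neck let $R=E_0(x)-\chi(v)E_0(x_H)-\chi(u)E_0(x_V)$. We ask that $E_0(x_H)$ equal $-R$ for $\sqrt t\le|u|\le1$ and vanish for $|u|<\sqrt t$, and we ask the same of $x_V$ in terms of $v$. These conditions imply $E_0(x)=0$. Together with $E(X_P)=o_P$ they form a system on the closed spheres,
\begin{equation}\label{system}
E(\exp\xi_P)-o_P=-R_P(\xi),
\end{equation}
where $R_P$ collects the terms $R$ from the half necks next to $P$.

We estimate $R$ in $L^4$ on the half $\sqrt t\le|u|\le1$, in the metric $|du|^2$. The other half is treated in the same way. At $\xi=0$, Lemma \ref{chart} gives $R=O(t)\,d\bar u$, and the cutoffs contribute terms of the same size. In general
\begin{align*}
R={}&[Q(x)-Q(x_H)]\,\overline{\partial x_H}+\chi(u)[Q(x)-Q(x_V)]\,\overline{\partial x_V}\\
&+x_V\bar\partial\chi+Q(x)\,\overline{x_V\partial\chi}+t\,(1+Q(x))(0,0,\bar\partial b)^{\top}.
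\end{align*}
Vary $x_H$ and $x_V$ by functions of unit $W^{1,4}$ norm vanishing at $0$. By Morrey's inequality these maps and their variations are $O(|u|^{1/2})$ and $O(|v|^{1/2})$ respectively. Recall that $Q$ does not depend on $\re w$. The first bracket and its variation are thus $O(|v|^{1/2})=O(t^{1/4})$. The second bracket and its variation are $O(|u|^{1/2})$, and for any function $y(v)$ a change of variables gives
\[\int|u|^2\,|dy|^4_{u}\,dA_u=\int_{t\le|v|\le\sqrt t}|v|^2\,|dy|_v^4\,dA_v\le t\,\|dy\|_{L^4}^4 .\]
The variations of the remaining terms are $O(t^{1/2})$. Hence $\|R_P(0)\|_{L^4}\le C\eps$, and on a fixed small ball $R_P$ has Lipschitz constant $C\eps^{1/4}$ with respect to $\sup_P\|\xi_P\|_{W^{1,4}}$.

Restrict $\xi_P$ to a fixed complement of $\ker D$. The left side of \eqref{system} is then a local diffeomorphism in $(\xi_P,o_P)$, and the contraction principle gives the solution and its bound. For fixed $\xi$ the forms $R_P(\xi)\in L^4$ are continuous in the frames and sizes, so the fixed point is continuous too.
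\end{proof}

We use this solution from now on. It is smooth wherever it is pseudoholomorphic, by elliptic regularity. Restrict all fluxes to $\mathfrak g$. The part in $\so(3)^*$ is the \emph{force} and the number $F(B)$ is the \emph{torque}. Under $G$ the force rotates and the torque is unchanged. Let $F_P$ be the total outward flux through the necks at $P$, computed after moving these necks so that they continue $X_P$.

\begin{lemma}\label{force}
Identify $\so(3)^*$ with $\so(3)$ by a suitable nonzero multiple of the invariant inner product.
\begin{enumerate}
\item The force of $\Phi(x)$ through a neck, from $H$ to $V$, is $tA+O(\eps^{3/2})$.
\item The restriction of $F_P$ to $\mathfrak k_P$ has norm at most $C\eps|F_P|$. Moreover $F_P=0$ if and only if $o_P=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $x^0=(u,v,0)$. By Lemma \ref{glue} there is a circle $\tau=\mathrm{const}$, $|\tau|\le1$, on which $x-x^0$ and its total variation are $O(\eps)$. Stokes' theorem on the cone over this loop gives
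\[F(W)=-\tfrac32\oint\psi_o\big(W(o),x^0,dx^0\big)+O(\eps^{3/2}).\]
Write $\psi_o=\re(\mu\,du\wedge dv\wedge dw)$. The constant $\mu\neq0$ is imaginary because $\kappa^*\psi=-\psi$. Since $u\,dv-v\,du=2it\,d\theta$ on the circle, the integral is a fixed nonzero multiple of $t\,dw(W(o))$, hence of $t\langle We_0,e_1\rangle$. This proves (1).

By \eqref{closed}, $F_P(W)=\lambda_W(o_P)+O(\eps|o_P||W|)$. Statement (2) follows from the choice of $O_P$ and the vanishing of $\lambda_W$ for $W\in\mathfrak k_P$.
\end{proof}

\section{Curves with Torsion in $\CP$}
We must choose a configuration for which all $o_P$ vanish and the holonomy is trivial. The torques are too small to appear in Lemma \ref{force}, so we first compute them on the vertical components.

Number the nodes at a component of valence $\nu$ by $k=0,\dots,\nu-1$. Write their sizes as $\eps s_k$, and let $\alpha_k$, or $(\alpha_k,\beta_k)$ on $V$, be the angles of their frames. We take $\alpha_0=\beta_0=0$. On $V$ the nodes lie at $z_k=e^{-i(\alpha_k+\beta_k)}$. Put
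\begin{equation}\label{torque}
c_k=s_ke^{i\alpha_k},\qquad
T_k=\sum_{j\ne k}\frac{s_js_k\sin(\beta_k-\beta_j)}{|z_j-z_k|^2}.
\end{equation}

\begin{lemma}\label{blowup}
Let $\eps\to0$ along a sequence of configurations, each with a chosen vertical component on which $o_P=0$, and let the $s_k,\alpha_k,\beta_k$ converge. A subsequence of $(f-e_0)/\eps$ converges smoothly on compact subsets of $V\setminus\{z_k\}$ to a map $Y$ into $T_{e_0}S^4$. In the limit $\sum c_k=0$, and up to a fixed real factor $\partial Y/\partial z$ is the vector \eqref{plane} with
\begin{equation}\label{weier}
n=-\frac12\sum_k\frac{\bar c_k}{(z-z_k)^2},\qquad
zm=-\frac12\sum_k\frac{c_kz_k^2}{(z-z_k)^2}.
\end{equation}
The outward torque through the $k$-th neck is $C_0\eps^2(T_k+o(1))$ for a fixed $C_0\ne0$.
\end{lemma}
\begin{proof}
The map $\pi\circ\Phi$ is constant on the $v$-axis, so
\begin{equation}\label{proj}
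\pi\Phi(u,v,w)=e_0+d(\pi\Phi)_0(u,0,w)+O\big((|u|+|w|)(|u|+|v|+|w|)\big).
\end{equation}
By Lemma \ref{glue}, \eqref{ansatz} and \eqref{ends}, $f-e_0=O(\eps)$ on compact subsets of $V\setminus\{z_k\}$. The interior derivatives of a harmonic map of small oscillation are bounded by multiples of that oscillation. So a subsequence converges smoothly to a harmonic map $Y$ whose derivative $\partial Y/\partial z$ has the form \eqref{plane}.

Near a node we have $u=t/v$ and $b-l/2=\log|v|$. Hence \eqref{proj} shows that $Y$ is the sum of a real linear function of $1/v$, the term $s_k\log|v|\,\gamma_k'Ae_0$, and a bounded function. Divide $Y$ by the constant $\langle Ae_0,e_1\rangle$. Then $\partial Y$ is meromorphic with at most double poles at the $z_k$. The residues of $\partial Y_1$ and $\partial\bar Y_1$ are $c_k/2$ and $\bar c_k/2$, while $\partial Y_2$ and $\partial\bar Y_2$ have none. This gives $\sum c_k=0$. It also shows that $n$ and $zm$ are linear combinations of the $(z-z_k)^{-2}$, and the residues of $-zn$ and $m$ fix the coefficients as in \eqref{weier}.

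Integration yields
\[Y_2=\mathrm{const}+\sum_ks_ke^{i\beta_k}p_k,\qquad p_k=\re\frac{z_k}{z-z_k}.\]
On a small circle around $z_k$, for $j\neq k$,
\[\oint(p_j*dp_k-p_k*dp_j)=2\pi\re\frac{z_jz_k}{(z_k-z_j)^2}=-\frac{2\pi}{|z_j-z_k|^2}.\]
Thus $\oint\im(\bar Y_2*dY_2)=-2\pi T_k$. The formula for the torque follows from \eqref{down}.
\end{proof}

Since the sequence was arbitrary, the error in the torque is $o(1)$ uniformly over all vertical components with $o_P=0$. We call
\[s_k=1,\quad\alpha_k=2\pi k/\nu,\quad\beta_k=0\ \ (\nu=2),\quad\beta_k=2\pi k/3\ \ (\nu=3)\]
the \emph{symmetric position}. The discs of Lemma \ref{chart} are taken small enough to be disjoint there. For $\nu=2$ the surfaces $Y$ are the catenoid and its deformations in $\R^4$ found by Hoffman and Osserman \cite{HO}.

\begin{lemma}\label{models}
Near the symmetric position $Y$ is an immersion. If only the $\beta_k$ are varied, then $T_1=\frac12\tan(\beta_1/2)$ for $\nu=2$. For $\nu=3$, the triples $(T_0,T_1,T_2)$ obtained from any neighborhood of the symmetric position cover a neighborhood of $0$ in the plane $\sum T_k=0$.
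\end{lemma}
\begin{proof}
After multiplication by $\prod(z-z_k)^2$, the functions $m$ and $n$ become polynomials of degree at most $2\nu-3$. The map $Y$ is an immersion if they have no common zero on the Riemann sphere, which is an open condition. In the symmetric position they are nonzero multiples of $1$ and $z$ for $\nu=2$, and of $z^3+2$ and $2z^3+1$ for $\nu=3$. This proves the first statement. The second is immediate from \eqref{torque}.

For $\nu=3$ take indices modulo $3$ and write $\beta_{k+1}-\beta_k\equiv2\pi/3+\eta_k$, where $\sum\eta_k=0$. Then
\[T_k=a(\eta_{k-1})-a(\eta_k),\qquad
a(\eta)=\frac{\sin(2\pi/3+\eta)}{2-2\cos(4\pi/3+\eta)}=\frac{\sqrt3}{6}-\frac{\sqrt3}{18}\eta^2+O(\eta^3).\]
Put $\eta_k=\re(\sigma e^{2\pi ik/3})$ with $\sigma\in\C$. The triple $(T_k)$ is then an invertible real linear function of $\sigma^2$, plus $O(|\sigma|^3)$. It has local degree $\pm2$ at $\sigma=0$, which proves the last statement.
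\end{proof}

Now fix $g\ge2$. Start with two copies of an equilateral triangle in $\R^3$ joined along their boundaries. Then, $g-2$ times, replace a face by the other three faces of a regular tetrahedron erected on it. The result is a triangulated sphere mapped to $\R^3$, with $g+1$ corners, $3g-3$ edges and $2g-2$ faces. Self-intersections do not matter. The same steps realize all edge lengths close to $1$, by a polyhedron depending continuously on them.

Let $\Gamma$ be the dual graph. It is trivalent and has first Betti number $g$. A \emph{flow} on $\Gamma$ is an odd function on oriented edges whose outward values at each vertex sum to zero. The edge vectors of the polyhedron form a flow with values in $\R^3$. The real flows are the differences of real functions on the corners.

Fix an integer $\rho$ with $0\le\rho\le2g-2$. Label $\rho$ vertices of $\Gamma$ by $V$ and the others by $H$. Choose a small real flow $T^0$ such that
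\begin{itemize}
\item its values on the oriented edges are pairwise distinct, and so nonzero;
\item at each vertex its outward values are attained at a regular point of the map $(\beta_1,\beta_2)\mapsto(T_k)$ of Lemma \ref{models}, close to the symmetric position.
\end{itemize}
The outward values at one vertex can be any triple with sum zero. So almost every small flow has these properties, by Lemma \ref{models} and Sard's theorem.

Let $N\ge1/\eps$ be an integer. Orient each edge $a$ of $\Gamma$ and subdivide it into $N_a\in\{N,N+1\}$ nodes so that the labels $H$ and $V$ alternate. At a bivalent component the incoming node has number $0$. We consider the following unknowns, each with a base value:
\begin{itemize}
\item the relative size $s_q$ of each node $q$, with base value $1$;
\item the angles $\alpha_k$, $k\geq1$, at each component, with base values $2\pi k/\nu$;
\item the angles $\beta_k$, $k\ge1$, at each vertical component, with the base values for which the $T_k$ agree with $T^0$; for a bivalent component on $a$ this value is $\beta_a^0=2\arctan(2T^0_a)$;
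\item a number $\mu_a$ for each edge of $\Gamma$, with base value $1$, and a real flow $T$ on $\Gamma$, with base value $T^0$.
\end{itemize}
Let $\mathcal B$ be the closed ball of radius $\delta$ about the base values in the maximum norm.

\begin{lemma}\label{closing}
For every sufficiently small $\delta$ and all sufficiently small $\eps$, there is a point of $\mathcal B$ at which all $o_P$ vanish and the holonomy is trivial. The torque through every neck on the edge $a$ is then $C_0\eps^2T_a$.
\end{lemma}
\begin{proof}
We impose three groups of equations. Throughout, $o(1)$ refers to $\eps\to0$ and is uniform in $N$.

\emph{Forces.} We ask that the force through each node $q$ on $a$ have length $\eps\mu_a|A|$. At a trivalent component we ask that the total outward force be parallel to the axis. At a bivalent component we ask only that it lie in the span of the axis and $A$. By Lemma \ref{force}(1) these equations have the form
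\begin{equation}\label{eqA}
s_q-\mu_a=o(1),\qquad\sum_kc_k=o(1)\ \ (\nu=3),\qquad\im\sum_kc_k=O(\eps^{1/2})\ \ (\nu=2).
\end{equation}
Let $\mathcal B_1\subset\mathcal B$ be their solution set. There the two outward forces at a bivalent component have the same length. Their sum is thus perpendicular to their difference, which is $2\eps(A+O(\delta))$. Since $\mathfrak k_V$ is spanned by the axis and $B$, Lemma \ref{force}(2) gives $|F_P|\le C(\eps+\delta)|F_P|$ at every vertical component. Hence $F_P=0$ and $o_P=0$ at these components.

\emph{Torques.} At each vertical component we ask that the outward torques through the nodes with $k\ge1$ be $C_0\eps^2$ times the corresponding values of the flow $T$. On $\mathcal B_1$, Lemma \ref{blowup} puts these equations in the form
\begin{equation}\label{eqB}
T_k(s,\alpha,\beta)-T_{a(k)}=o(1),
\end{equation}
where $a(k)$ is the edge through the $k$-th node, oriented outward. Let $\mathcal B_2\subset\mathcal B_1$ be their solution set. There the node with $k=0$ has the prescribed torque as well, because $F_P=0$. Every node meets a vertical component, so all torques are given by $T$. In particular $F_P(B)=0$ at the horizontal components, and the argument above now applies to them. On $\mathcal B_2$, therefore, all $o_P$ vanish and the flux is conserved.

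\emph{Holonomy.} At a point of $\mathcal B_2$ the three outward forces at a vertex of $\Gamma$ sum to zero and have lengths $\eps\mu_a|A|$. Consider the polyhedron with these edge lengths. A unique rotation carries the three forces to the edge vectors of the corresponding face, and we move the component by it. The two ends of each edge $a$ now see the same force. The $SO(3)$-holonomy along $a$ fixes this force, so it is conjugate to $\exp(\Theta_aA)$ by a rotation taking the direction of $A$ to that of the force.

We construct a continuous real choice of $\Theta_a$. Let $t_j$ be the size of the $j$-th node on $a$ and $l_j=\log(1/t_j)$. In its chart the forward force is $\pm t_jA+O(\eps^{3/2})$, with the upper sign when we pass from $H$ to $V$. By \eqref{ends}, the charts of two consecutive nodes differ in $SO(3)$ by
\[\exp(\pm\tfrac12t_jl_jA)\cdot r\cdot\exp(\mp\tfrac12t_{j+1}l_{j+1}A)\cdot(1+O(\eps)).\]
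Here $r$ is a rotation about an axis perpendicular to $A$. By \eqref{eqA} its angle is $\pi+O(\eps^{1/2})$. Change the charts successively to absorb the half turns, each of which reverses $A$. Then rotate each chart through an angle $O(\eps^{1/2})$, about an axis perpendicular to $A$, so that its forward force is a positive multiple of $A$.

Since the force is conserved, consecutive charts now differ by exactly $\exp(\theta_jA)$, where $\theta_j$ is small and continuous on $\mathcal B_2$. Rotations about axes perpendicular to $A$ affect $\theta_j$ only to second order, so
\[\theta_j=\tfrac12(t_jl_j+t_{j+1}l_{j+1})+O(\eps).\]
The two ends of $a$ contribute angles that stay in short arcs and hence have bounded continuous lifts. Adding up, and using $N\ge1/\eps$, we obtain
\[\frac{\Theta_a}{N_a\,\eps\log(1/\eps)}=\frac1{N_a}\sum_{q\in a}s_q+o(1).\]
We ask that $\Theta_a$ equal a period of $s\mapsto\exp(sA)$ nearest to $N_a\eps\log(1/\eps)$. This makes the $SO(3)$-holonomy trivial.

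By \eqref{ends} again, the $SO(2)$-holonomy along $a$ has a continuous angle $\sum\beta_1+O(N\eps)+O(1)$. The sum is over the $N/2+O(1)$ bivalent vertical components on $a$. Let $\bar\beta_a$ be the average of these $\beta_1$. For each cycle $Z$ in a fixed basis of $H_1(\Gamma;\mathbf Z)$ we ask that the total angle equal a multiple of $2\pi$ nearest to $\frac N2\sum_{a\in Z}\pm\beta_a^0$. On $\mathcal B_2$ the holonomy equations thus read
\begin{equation}\label{eqC}
\frac1{N_a}\sum_{q\in a}s_q-1=o(1),\qquad\sum_{a\in Z}\pm(\bar\beta_a-\beta^0_a)=o(1).
\end{equation}

\emph{Solution.} The error terms in \eqref{eqB} and \eqref{eqC} are continuous on the closed sets $\mathcal B_1$ and $\mathcal B_2$. Extend them to $\mathcal B$ with the same bounds by Tietze's theorem. A solution of the extended system satisfies \eqref{eqA} and so lies in $\mathcal B_1$. It then lies in $\mathcal B_2$, and so it solves the original equations.

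The left sides of \eqref{eqA}--\eqref{eqC} vanish at the base values and have uniformly bounded second derivatives in the maximum norm. Their linearization $\mathcal L$ is inverted in the following order, dots denoting variations.
\begin{enumerate}
\item The first equations of \eqref{eqA} and \eqref{eqC} determine $\dot\mu_a$ and $\dot s_q$.
\item The rest of \eqref{eqA} determines the $\dot\alpha_k$.
\item At the bivalent vertical components on $a$, \eqref{eqB} gives $\dot\beta_1=r_a\dot T_a$ plus known terms, where $r_a=4/(1+4(T_a^0)^2)$.
\item The rest of \eqref{eqC} prescribes $\sum_{a\in Z}\pm r_a\dot T_a$ for each basic cycle. This determines $\dot T$, since $\sum r_a\dot T_a^2$ is positive definite on flows.
\item At the trivalent vertical components \eqref{eqB} determines the $\dot\beta_k$, by the choice of $T^0$.
\end{enumerate}
Each step involves only averages and boundedly many other terms. Hence $\|\mathcal L^{-1}\|\le C$ independently of $N$. If $y$ is the deviation from the base values, the system takes the form $y=\mathcal L^{-1}\big(O(|y|^2)+o(1)\big)$. For small $\delta$, and then small $\eps$, the right side is a continuous map of the ball $|y|\le\delta$ to itself. Brouwer's theorem gives a solution.
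\end{proof}

\begin{theorem}\label{main}
Let $g\ge2$ and let $e$ be an even integer with $|e|\le4(g-1)$. There is a sequence of linearly full minimal immersions of the closed oriented surface of genus $g$ in $S^4$, with normal Euler number $e$ and areas tending to infinity. None of them is superminimal or factors through a nontrivial covering. Their lifts are simple immersed curves with torsion, of degree $d=1-g+e/2$.
\end{theorem}
\begin{proof}
A reflection of $S^4$ changes the sign of $e$ and preserves the other properties of the immersions. So assume $e\ge0$ and take $\rho=e/2$. Fix $T^0$ and $\delta$ so small that $Y$ is an immersion for all the parameters that occur, and that the values of $T$ remain distinct. For each small $\eps$, Lemma \ref{closing} gives a curve $X:M\to\CP$. The surface $M$ has genus $b_1(\Gamma)=g$. We verify the assertions as $\eps\to0$.

\emph{The map $f$ is an immersion.} Suppose there are branch points for a sequence $\eps\to0$, and pass to a subsequence. If they stay away from the nodes on a horizontal component, then near them $f$ converges, modulo $G$, to the embedding of a great sphere. If they stay away from the nodes on a vertical component, the rescaled maps converge to the immersion $Y$. Otherwise they lie on necks, at points $(u_0,v_0)$ tending to $(0,0)$. Then $|u_0|=t/|v_0|$ is much larger than $\eps$. On the annulus $\frac12\le|u/u_0|\le2$ we have $x=(u,v,0)+O(\eps)$ after a translation in $\re w$. By \eqref{proj}, $(f-e_0)/|u_0|$ converges there to an injective linear function of $u/|u_0|$. In all three cases the convergence is smooth, because $f$ is harmonic. This is a contradiction.

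\emph{Degree and area.} Let $n_H$ and $n_V$ count the components of each type. Cut $M$ along the central circles of the necks, whose images are short loops, and cap with small discs. This shows that $d=n_H-n_V$. There are $2n_V+\rho$ nodes, so $g-1=(2n_V+\rho)-n_H-n_V$. Hence $d=1-g+\rho$, and by \eqref{de} the normal Euler number is $2\rho=e$. Each horizontal component contributes at least $4\pi-o(1)$ to the area of $f$, and $n_H\to\infty$.

\emph{The curve has torsion.} It is not vertical. It is not horizontal, since on a vertical component $X$ converges to a fiber while $df$ tends to zero. If it had null torsion, the mirror image of $f$ would have a horizontal lift of degree $1-g-\rho<0$, which is impossible.

\emph{The map $f$ is linearly full.} Consider the $2$-vector $\oint f\wedge*df$ of a neck. By the symmetry $\kappa$ it lies in $\so(3)\oplus\so(2)$. By \eqref{down} its two parts are multiples of the force and the torque, and both are nonzero. If $f$ lay in a hyperplane, all these $2$-vectors would annihilate its normal. The normal would then lie in $\R^3$ and be parallel to every force. But the forces at a vertex of $\Gamma$ are not parallel.

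\emph{The map $f$ is not a cover.} Suppose $f$ factors through a covering $M\to M'$ of degree greater than one, where $M'$ need not be orientable. The degree is at most $2g-2$, and the covering is a local isometry of the hyperbolic metrics. The $3g-3$ edges of $\Gamma$ give annuli whose moduli tend to infinity. Their core geodesics have lengths tending to zero and cut $M$ into pairs of pants.

By the collar lemma these are the only short geodesics of $M$, and their images in $M'$ are simple and are pairwise disjoint or equal. The preimage of these images consists of short geodesics, hence of the same $3g-3$ curves. Each pair of pants therefore covers its image, and does so with degree one because its Euler characteristic is $-1$. It follows that two different pairs of pants have the same image, and so the same outward torques. This contradicts the distinctness of the values of $T$.

Finally, if $X$ factored through a branched covering, so would $f$. As $f$ is an immersion, the covering would be unbranched, hence trivial. Thus $X$ is simple.
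\end{proof}

\begin{corollary}\label{cor}
A closed curve with torsion of genus $g$ and degree $d$ exists in $\CP$ if and only if $-3(g-1)\le d\le g-1$. An immersion of a closed oriented surface of genus $g$ in $S^4$ is regularly homotopic to a non-superminimal minimal immersion if and only if $|e|\le4(g-1)$.
\end{corollary}
\begin{proof}
The conditions are necessary by Lemma \ref{necessary} and \eqref{de}. For $g=0$ they are never satisfied. For $g=1$ they say $d=e=0$, and this is realized by the Clifford torus. For $g\ge2$ apply Theorem \ref{main}. For the second statement we also use Hirsch's theorem \cite{Hirsch}: the normal Euler number of an immersion of a closed oriented surface in $S^4$ is even, and it determines the regular homotopy class.
\end{proof}

\begin{remark}
The curves of Theorem \ref{main} have $r_1=0$, $r_2=4(g-1)-e$ and $p=4(g-1)+e$. For $e=4(g-1)$ they are nowhere tangent to $\mathcal H$ or to $\mathcal V$, and for $e=-4(g-1)$ their torsion has no zeros. We do not claim that the curves are embedded, and their conformal structures lie near the boundary of the moduli space. Which Riemann surfaces carry a curve with torsion remains open.
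\end{remark}

\end{document}
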